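# Symplectic Solutions of the Yang–Baxter Equation from Real Quadratic Units

Claude

*Autonomous unpublished manuscript*

**Abstract.** For infinitely many ranks $m$, and infinitely many real quadratic units $q$ in each rank, we construct a solution of the Yang–Baxter equation of type $sp(2m)$ whose dimension is the *quantum* dimension of the vector representation. These solutions define compact quantum groups of Kac type with the same representation category as $PSp_q(2m)$. The first has the parameters of Jaeger's Higman–Sims model.

## 1. Introduction

Let $V$ be a finite dimensional complex vector space and $R$ an invertible operator on $V\otimes V$. With $R_1=R\otimes1$ and $R_2=1\otimes R$, the Yang–Baxter equation reads
$$R_1R_2R_1=R_2R_1R_2.\tag{1}$$
Every fiber functor on the category of $U_q(\mathfrak g)$-modules gives solutions of (1), and more general module categories give solutions of its dynamical version. A basic problem is to find these structures.

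Arnaudon, Buffenoir, Ragoucy and Roche [ABRR] constructed the standard dynamical twist for every $\mathfrak g$. They also raised the question of converting it into a constant twist for $sl(n)$. This can be done in type $A$, and only there [BRT]. Their linear equation also yields twists for all Belavin–Drinfeld triples [ESS]. In all these solutions a module keeps its classical dimension, and link invariants require a weighted trace.

For $sl(2)$ there are further fiber functors, given by bilinear forms of any size [Bi]. For some of them the dimension equals the quantum dimension and no weight is needed. For $sp(2m)$ with $m\ge2$ and $q>1$, the known source of this behaviour is Jaeger's spin model on the Higman–Sims graph [Ja]. It lives on the even part of $U_q(sp(4))$, with $q$ the golden ratio [Ku]. We show that its parameters begin an infinite family, in both $q$ and the rank.

**Theorem.** *Let $m\ge2$, $n=2m+1$ and $k\ge1$, with $kn$ prime to $6$. Put $q=\frac12(k+\sqrt{k^2+4})$ and $\lambda=-q^{-n}$.*

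1. *There is a solution $R$ of (1) with $\dim V=\sum_{j=1}^m(q^{2j}+q^{-2j})$ such that the operator $e$ defined by $R-R^{-1}=k(1-e)$ has rank one and*
$$Re=eR=\lambda e,\qquad R_1R_2e_1=e_2e_1,\qquad R_2R_1e_2=e_1e_2.\tag{2}$$
*The ordinary partial traces are scalars: $\mathrm{Tr}_i\,e=-1$ and $\mathrm{Tr}_i\,R^{\pm1}=-\lambda^{\mp1}$ for $i=1,2$.*
2. *The category $\mathrm{Rep}\,PSp_q(2m)$ of finite dimensional $U_q(sp(2m))$-modules with weights in the root lattice has a fiber functor $F$ with $\dim F(X)=\dim_qX$ for all $X$.*
3. *This functor can be chosen unitary.*

The construction starts from a Haagerup–Izumi fusion category with an automorphism. Section 3 attaches to the category a fusion category of type $D_4$ and a module over it. Section 4 obtains $R$ as a trace twisted by the automorphism. Section 5 produces the automorphisms from the finite quantum dilogarithms of Radchenko and Wheeler [RW].

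Several ingredients have precedents. Haagerup–Izumi categories of every odd order were constructed in [Hu, GSY]; we need versions with an extra symmetry. Our passage to them from dilogarithms parallels Izumi's de-equivariantization of near-group categories [Iz]. For the Fibonacci category, Proposition 2 is due to He and Liu [HL], who also use commuting left and right actions. Proposition 3 categorifies a variant of the Lusztig–Vogan module [LV, Lu]. The trace is modelled on the way Bazhanov and Sergeev obtain $R$-matrices from the tetrahedron equation [BS].

## 2. Notations

Categories are $\mathbb C$-linear, and module categories are semisimple. We use internal Hom and module functors as in [EGNO, Ch. 7]. We write $X(f)$ for $1_X\otimes f$ and simply $f$ for $f\otimes1_X$. The symbol $[P]$ is $1$ if $P$ holds and $0$ otherwise.

Let $\Gamma$ be a cyclic group of order $N\ge5$ prime to $6$, and let $\delta^2=N\delta+1$ and $b^2=\delta^{-1}$. Let $(A_{g,h})_{g,h\in\Gamma}$ satisfy
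$$A_{g,h}=A_{-h,g-h},\qquad A_{g,0}=[g=0]+(1-\delta)^{-1},\tag{3}$$
$$\sum_jA_{j+g,h}A_{h,j}=[g=0]-\delta^{-1}[h=0],\tag{4}$$
$$\sum_jA_{j,g+h}A_{g,j+a}A_{h,j+c}=A_{g+c,a}A_{h+a,c}-\delta^{-1}[g=h=0].\tag{5}$$
These imply equations (4.7)–(4.10) of [EG] with $\omega=1$. The quartic one follows by applying (5) and then (4), as in [Hu].

By [EG, Theorem 2] there is then a strict fusion category $\mathcal C$ with simple objects $g$ and $g\rho=\rho(-g)$, for $g\in\Gamma$. One has $\rho^2=1\oplus\bigoplus_gg\rho$, with inclusions $S,T_g$ and projections $\bar S,\bar T_g$. Moreover $g(S)=S$, $g(T_h)=T_{h+2g}$, and
$$\rho(S)=\delta^{-1}S+b\sum_gT_gT_g,\qquad
\rho(T_g)=bS\bar T_{-g}+T_{-g}S\bar S+\sum_{h,j}A_{h+g,j+g}T_hT_{g+h+j}\bar T_j.\tag{6}$$
The formulas for $\rho(\bar S)$ and $\rho(\bar T_g)$ are obtained by reversing products, exchanging barred and unbarred letters, and transposing $A$.

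**Proposition 1.**

1. *Up to a unique isomorphism, $Q=1\oplus\rho$ has exactly one algebra structure with $\rho\cdot\rho\ne0$. Hence an object $y$ of a $\mathcal C$-module category with internal End equal to $1\oplus\rho$ carries a unique $\kappa:\rho y\to y$ such that*
$$\kappa\,\rho(\kappa)=c_0\bar S+\kappa\bar T_0,\qquad c_0=b\delta/(\delta-1).\tag{7}$$
*It generates a copy of the category $\mathcal M$ of right $Q$-modules.*
2. *A module endofunctor $\Phi$ of $\mathcal M$ with $\Phi(y)=B\otimes y$, for a vector space $B$, is isomorphic to $B\otimes\mathrm{id}$.*

*Proof.* Write the product on $\rho^2$ as $(c\bar S,c'\bar T_0)$. By (3) and (6), associativity is equivalent to $c(1-\delta^{-1})=bc'^2$. A unique rescaling of $\rho$ makes $c'=1$.

A module functor is determined by $\Phi(y)$ and $\Phi(\kappa)=J\otimes\kappa$. Relation (7) gives $J^2=1$ and $J^2=J$, so $J=1$. $\square$

Let $W$ be a simply laced Weyl group with simple roots $\alpha_i$. Let $\Lambda$ be the tensor product of $\Gamma$ with the root lattice. Then $\Lambda=\Gamma\alpha_i\oplus\alpha_i^\perp$, and we put $\mathcal C_i=\mathcal C\boxtimes\mathrm{Vec}_{\alpha_i^\perp}$.

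The category $\mathcal C_i$ is generated by $\Lambda$ and an object $\rho_i$ with $\rho_it=s_i(t)\rho_i$. Its copy of $\mathcal C$ is said to have colour $i$, and the morphisms of that copy carry a superscript $i$. Thus $t(T^i_g)=T^i_{g+(t,\alpha_i)}$.

If $w\alpha_j=\alpha_i$, we write $X\mapsto X^w$ for the isomorphism $\mathcal C_i\to\mathcal C_j$ which is the identity on $\mathcal C$ and $w^{-1}$ on $\Lambda$.

## 3. Categories attached to a Weyl group

**Proposition 2.** *There is a fusion category $\mathcal H_W$ generated by the $\mathcal C_i$, with simple objects $t\rho_w$ for $t\in\Lambda$ and $w\in W$. It has the following properties.*

1. *Reduced words for $w$ are canonically isomorphic to $\rho_w$, compatibly with reduced products.*
2. *If $w\alpha_j=\alpha_i$, these isomorphisms extend to $\beta_w:X\rho_w\to\rho_wX^w$, natural and multiplicative in $X\in\mathcal C_i$.*

*Proof.* **Construction.** Let $\mathcal V$ be the semisimple category with simple objects $v_{tw}$. Make it a free left $\mathcal C_i$-module on the $v_w$ with $s_iw>w$. Make it a free right $\mathcal C_j$-module on the $v_w$ with $ws_j>w$.

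These actions commute. Indeed, consider the part of $\mathcal V$ on a double coset $\langle s_i\rangle w\langle s_j\rangle$, with $w$ minimal. If $s_iw\ne ws_j$, it is $\mathcal C_i\boxtimes_\Lambda\mathcal C_j$, with $\Lambda$ twisted by $w$. Otherwise we take it to be the regular bimodule $\mathcal C_i\cong\mathcal C_j$.

All these structures agree on $\Lambda$. So $\mathcal V$ is a bimodule over the free product $\mathcal F$ of the $\mathcal C_i$ amalgamated over $\Lambda$. Since $v_1$ commutes with every $\mathcal C_i$, the functor $X\mapsto Xv_1$ is a bimodule functor.

For words $X,Y$ put $\mathrm{Hom}_{\mathcal H_W}(X,Y)=\mathrm{Hom}(Xv_1,Yv_1)$, and add direct sums. Morphisms can be multiplied by words on either side, and properties 1 and 2 hold by construction. Rigidity will follow from that of the generators. It remains to prove the interchange law: morphisms applied to disjoint parts of a word commute. This holds if one of them comes from $\mathcal F$.

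**Reduction.** We use induction on the total length. By the theorems of Tits and Matsumoto, morphisms are generated by those of $\mathcal F$ and by braid moves, without passing through longer words. So it suffices to consider braid moves $f,f'$ at the two ends of a word $\Delta_I\,c\,\Delta_J$. Here $I,J$ are pairs of simple reflections and $\Delta_I,\Delta_J$ are their longest words.

Let $\ell$ be the length of $\Delta_Ic$. The following commute with $f'$: morphisms of $\mathcal F$, morphisms between words shorter than $\ell$, and left multiples of the latter by a letter. These suffice to split any non-reduced word of length $\ell$ into shorter words. Indeed, after its first letter $\rho_i$, the rest is either non-reduced or can be rewritten to begin with $\rho_i$.

Hence $f$ commutes with $f'$ if $\Delta_Ic$ is not reduced. The same holds if $c\Delta_J$ is not reduced. We may therefore assume that $c=w$ is minimal in $W_IwW_J$. Put $K=I\cap wJw^{-1}$, so that $W_I\cap wW_Jw^{-1}=W_K$.

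If $K$ is empty, the whole word is reduced and there is nothing to prove.

Suppose $K=\{s\}$, with $sw=wr$. Write $\Delta_I=us$ and $\Delta_J=ru'$. Our four words consist of the reduced word $uwu'$ with two letters $\rho$ inserted in the slots $0,1,2,3$ around its three factors. The moves of these letters form three squares. In them the two letters cross $(u,w)$, $(u,u')$ and $(w,u')$ respectively.

The first and third squares commute by induction. The boundary of their union consists of two paths from slots $(0,0)$ to slots $(3,3)$. One is $\beta_{uwu'}$ at $\rho^2$, by multiplicativity. The other is $\beta_{u'}\beta_w\beta_u$ at $\rho^2$. These agree, since they are natural and agree on simple objects. So the middle square commutes, as required.

Suppose $K=I$ and $w\ne1$. Write $\Delta_J=ur$ and $wu=\tilde uw$. Then $f'$ is the composite of the maps $wur\to\tilde uwr\to\Delta_Iw$, the braid move on this $\Delta_I$, and the analogous maps back. Each map either leaves the last letter untouched or takes place to the right of $\tilde u$. In the first case it commutes with $f$ by induction. In the second it does so because $\Delta_I\tilde u$ is not reduced.

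**The case $I=J=\{1,2\}$, $w=1$.** Suppose first that the colours commute. We must compare two maps $\rho_1^2\rho_2^2\to\rho_2^2\rho_1^2$, moving the letters $\rho_2$, respectively $\rho_1$, one at a time. By naturality and multiplicativity of $\beta$, each is the sum of the canonical maps $XY\to YX$ over the simple summands of $\rho_1^2$ and $\rho_2^2$.

Suppose the colours are adjacent. We must compare the two maps $121121\to212212$, passing through $121212$ and through $212121$. Precompose them with $\rho_1\rho_2(S^1)$ or $\rho_1\rho_2(T_a^1)$, and postcompose with $\rho_2\rho_1(\bar S^2)$ or $\rho_2\rho_1(\bar T^2_c)$. Braid moves on words of length at most five form no loops, so we suppress them. Naturality of $\beta$ then reads $\rho_1\rho_2(z^1)=z^2$ and $\rho_2\rho_1(z^2)=z^1$.

For the first map, insert $1=\rho_1(S^2\bar S^2+\sum_gT_g^2\bar T_g^2)$ at the word $122122$ and apply (6). The four components are
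$$\begin{aligned}
\bar T^1_cT^2_a&=T^2_aS^1\rho_2(\bar T^1_{a+c})\bar S^1+S^2\rho_1(T^2_{a+c})\bar S^2\bar T^1_c
+\sum_{g,h}A_{a-g,\,a-g-c+h}\,T^2_gT^1_{a+h-g}\bar T^2_{c+g-h}\bar T^1_h,\\
\bar T^1_cS^2&=S^2\rho_1(S^2)\bar T^1_c\rho_1(\bar S^2)+b\sum_gT^2_{g-c}T^1_c\rho_1(\bar T^2_g),\\
\bar S^1T^2_a&=\rho_2(S^1)T^2_a\rho_2(\bar S^1)\bar S^1+b\sum_g\rho_2(T^1_g)\bar T^2_a\bar T^1_{g-a},\\
\bar S^1S^2&=\rho_2(S^1)S^2\bar S^1\rho_1(\bar S^2)+\delta^{-1}\sum_g\rho_2(T^1_g)\rho_1(\bar T^2_g).
\end{aligned}$$
The computation for the second map is the mirror image: reverse products, exchange barred and unbarred letters, exchange $1\leftrightarrow2$ and $a\leftrightarrow c$, and transpose $A$. The list is invariant under this operation. For the double sum this is the identity $A_{x,x-y}=A_{y-x,y}$ from (3), with $x=a-g$ and $y=c-h$. $\square$

The construction is compatible with inclusions of Dynkin diagrams and with automorphisms of $\Gamma$ preserving $A$. Put $z_i=\sum_gg\alpha_i$ in the Grothendieck ring, so that $\rho_i^2=1+z_i\rho_i$.

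**Proposition 3.** *There is an $\mathcal H_W$-module category $\mathcal M_W$ with simple objects $t\,m(w)$, where $w^2=1$ and $t\in\Lambda/(1-w)\Lambda$. With $s=s_i$ and $\alpha=\alpha_i$,*
$$\rho_i\,m(w)=\begin{cases}
m(sws)&w\alpha>0,\ w\alpha\ne\alpha,\\
m(sws)+z_i\,m(w)&w\alpha<0,\ w\alpha\ne-\alpha,\\
m(w)+m(sw)&w\alpha=\alpha,\\
(N-1)\,m(w)+z_i\,m(sw)&w\alpha=-\alpha.
\end{cases}\tag{8}$$

*Proof.* **The algebra.** The object $Q_W=\bigoplus_w\rho_w$ is a free left module and a free right module over each $Q_i=1\oplus\rho_i$. Left and right actions commute, as one sees on each double coset.

The right actions satisfy the braid relations. Indeed, the difference of the two maps $Q_W\Delta_I\to Q_W$ is left $Q_i$-linear for all $i$ and vanishes on the summand $1\cdot\Delta_I$. Acting along reduced words therefore defines a product on $Q_W$. It is right $Q_j$-linear for all $j$, hence associative.

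A right ideal containing $\rho_w$ contains every $\rho_{ws_j}$, so $Q_W$ is simple. Simple algebras in finite tensor categories are exact [CSZ, Theorem 7.1]. Hence the category $\mathcal M_W$ of right $Q_W$-modules is semisimple. Its generator satisfies
$$\dim\mathrm{Hom}(t\rho_wQ_W,Q_W)=[t=0].\tag{9}$$

**The rules (8) define a module over the Grothendieck ring.** Extend them by $\rho_it=s_i(t)\rho_i$. The quadratic relations are immediate. Let $B$ be the difference of the two sides of a braid relation. Then $B\rho_i=(z_j-\rho_j)B$, where $s_j=\Delta s_i\Delta$. So it suffices to check $B\,m(w)=0$ when $w\alpha_1,w\alpha_2>0$, since these elements generate the module under $\Lambda,\rho_1,\rho_2$.

If $w$ sends neither root into $\{\alpha_1,\alpha_2\}$, only the first rule occurs. If it sends exactly one there, it fixes that root, say $\alpha_1$. Both sides are then $m(uwu^{-1})+m(us_1wu^{-1})$, with $u=\Delta s_1$. In the remaining cases one side is as follows.

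| roots | action of $w$ | result |
|---|---|---|
| orthogonal | fixes them | $m(w)+m(s_1w)+m(s_2w)+m(\Delta w)$ |
| orthogonal | exchanges them | $m(w)+z_1m(\Delta w)$ |
| adjacent | fixes them | $m(w)+m(s_1w)+m(s_2w)+(1+z_1)m(\Delta w)$ |
| adjacent | exchanges them | $m(w)+z_1m(s_1ws_1)+z_1m(s_2ws_2)+(N-1)m(\Delta w)$ |

In each term $z_1$ may be replaced by $z_2$, because $\Gamma\alpha_1$ and $\Gamma\alpha_2$ agree modulo the stabilizer. So each result is symmetric in the two colours.

**Comparison.** Declare the elements $t\,m(w)$ orthonormal. Each $\rho_i$ is then self-adjoint. We claim that no $t\,m(s)$ occurs in $\rho_w\,m(1)$ when $sw>w$.

Take the building of the split group of type $W$ over $\mathbb F_9$, with the Frobenius involution over $\mathbb F_3$. Label each chamber by its position relative to its conjugate. The labels of the $s$-neighbours of a chamber are the involutions occurring in (8), as in [LV]. An occurrence would therefore give a chamber of label $s$ which is the projection of a rational chamber onto its $s$-panel. That panel is rational, so the projection is rational too. This is a contradiction.

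The claim gives $\langle\rho_s\rho_wm(1),t\,m(1)\rangle=\langle\rho_wm(1),s(t)m(1)\rangle$ for $sw>w$. By induction $m(1)$ satisfies (9). Hence $m(1)\mapsto Q_W$ defines an isometric module map into $K_0(\mathcal M_W)$. Each basis element goes to a simple class up to sign. The signs are positive by induction from (8), and all simple objects occur because $Q_W$ generates. $\square$

In rank one, $\mathcal M$ has simple objects $gy$ and $p$, with $\rho y=y+p$ and $\rho p=(N-1)p+\sum_ggy$. Put $U=\mathrm{Hom}(p,\rho p)$. An equivariant structure $j_g:gp\to p$ defines a representation of $\Gamma$ on $U$ by $D(g)f=\rho(j_{-g})\,g(f)\,j_g^{-1}$.

**Proposition 4.** *For a unique choice of $j$, the representation $D$ contains each nontrivial character of $\Gamma$ once.*

*Proof.* We compute the trace of $g\ne0$ on $\mathrm{Hom}(p,\rho^2p)$ in two ways. Decomposing $\rho p$ gives $\mathrm{Tr}D(g)\,\mathrm{Tr}D(-g)$, because the objects $hy$ are permuted freely. Decomposing $\rho^2$ gives $1$, because the $T_h$ are permuted freely.

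So the character of $D$ has squared norm $N-1=\dim U$. Thus $D$ is multiplicity free and misses exactly one character. Changing $j$ by $\chi$ twists $D$ by $\chi^{-2}$, and $N$ is odd. $\square$

From now on $W$ has type $D_4$, with central node $2$. We use only the nodes $1,2,3$. Put
$$p=m(-1),\qquad y_i=m(-s_i),\qquad x=m(-s_1s_2s_1),\qquad x'=m(-s_2s_3s_2).$$
The objects $p$ and $ty_i$ span a copy $\mathcal M_i$ of $\mathcal M$ in colour $i$. Put $U_i=\mathrm{Hom}(p,\rho_ip)$.

By Proposition 1, each element of $\alpha_i^\perp$ acts on $\mathcal M_i$ as the identity module functor, up to isomorphism. Hence, for any identifications of the translates of $p$ with $p$,
$$t\in\Lambda\ \text{ acts on }U_i\text{ as a multiple of }D\big(\tfrac12(t,\alpha_i)\big).\tag{10}$$

Let $\mathcal G$ be the category of Proposition 2 for the subdiagram $\{1,2\}$. The translates of $p,y_1,y_2,x$ span a $\mathcal G$-module $\mathcal P$. Likewise the translates of $p,y_2,y_3,x'$ span a module $\mathcal P'$ for the subdiagram $\{2,3\}$. We need to identify these two modules by a shift of colours.

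**Proposition 5.** *Every $\mathcal G$-module category with the fusion rules of $\mathcal P$ is equivalent to $\mathcal P$, with the same labelling of simple objects.*

*Proof.* In this proof the torus is $\Gamma\alpha_1\oplus\Gamma\alpha_2$. The stabilizer of $x$ is $K=\Gamma(\alpha_1-\alpha_2)$. Its internal End is $\mathcal A=\bigoplus_{t\in K}(t\oplus t\Delta)$, where $\Delta=\rho_1\rho_2\rho_1$. We show that the product of $\mathcal A$ does not depend on the module.

Choose a $K$-equivariant structure on $x$. This identifies the $\mathcal C_1$-module $\mathcal R$ generated by $x$ with the category of $\mathbb C[K]$-modules in $\mathcal C_1$. It also makes $y=\rho_1x=y_2$ equivariant under $s_1K=\alpha_2^\perp$. The map $\kappa:\rho_2y\to y$ is invariant, by its uniqueness. So $\mathcal M_2$ is identified with $\mathcal M$, with trivial action of $\alpha_2^\perp$. In particular $p$ becomes equivariant under the whole torus.

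Let $\Phi:\mathcal R\to\mathcal M_2$ be $\rho_1\rho_2$ followed by projection. It is a module functor. It is determined by $\Phi(x)=p$ together with the structure over $s_1s_2K=\alpha_1^\perp$ inherited from $x$.

Thus $p$ has two $\alpha_1^\perp$-equivariant structures. Changing the choice on $x$ by a character $\chi$ changes them at $s_2t$ by $\chi(-t/2)$ and $\chi(t)$ respectively. Since $3\nmid N$, we can make them equal. Then $\Phi$ is independent of the module, up to isomorphism. So is its adjoint $\Phi^*$, which is $\rho_2\rho_1$ followed by projection to $\mathcal R$.

Now $\Phi^*(y)$ is the sum of the $N$ distinct translates of $y$. Its projections $\pi_g$ are obtained from $\rho_2(\bar T^1_g)$ by composing with the appropriate translate of $\kappa$. The equivariant structure permutes them transitively, because $(\alpha_1-\alpha_2,\alpha_1)=3$. So they are determined up to a common scalar. Therefore, in the expansion
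$$\pi_g\circ\Phi^*(\kappa)=\sum_h\gamma_{gh}\circ\rho_1(\pi_h)\quad\text{on }\ \Phi^*(\rho_2y)\cong\rho_1\Phi^*(y),\tag{11}$$
the morphisms $\gamma_{gh}$ of $\mathcal R$ do not depend on the module.

Identify the summands of $\mathcal A$ by means of $K$ and the $K$-invariant map $\xi=\bar S^1\rho_1(\kappa):\Delta x\to x$. By duality, $\kappa$ and each $\pi_g$ are expressed through one $\xi$ and fixed morphisms of $\mathcal G$. It remains to express $\xi\circ\Delta(\xi)$ through one $\xi$ or none.

Precompose it with the inclusions of the summands of the middle $\rho_1^2$ in $\Delta\Delta$. By (6), the inclusion $\rho_1\rho_2(S^1)$ gives $\delta^{-1}\bar S^1\rho_1(\kappa\,\rho_2(\kappa))$, which is computed by (7). The inclusion $\rho_1\rho_2(T^1_g)$ gives $b\,\bar S^1\rho_1(f)$, where $f$ is a translate of $\pi_{-g}\circ\Phi^*(\kappa)$. This is computed by (11).

So the algebra $\mathcal A$ is determined, and the module is its category of modules. $\square$

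## 4. The solution attached to an automorphism

Let $\theta$ be an automorphism of $\Gamma$ with $A_{\theta g,\theta h}=A_{g,h}$. Let $\Gamma_0$ be its fixed subgroup and $k=|\Gamma_0|$. Let $\iota_\theta:\mathcal G\to\mathcal H_W$ raise colours by one and apply $\theta$. There are two functors from $\mathcal P$ to $\mathcal P'$.

- Proposition 5 gives an equivalence $\sigma$ with $\sigma(XM)\cong\iota_\theta(X)\sigma(M)$.
- Let $C$ be $\rho_1\rho_2\rho_3$ followed by projection. The maps $\beta$ give $C(XM)\cong\iota_1(X)C(M)$. This is compatible with the braid move of $\mathcal G$, since $s_1s_2s_3\cdot s_1s_2s_1$ is reduced.

Put $\mathcal E=\bigoplus_M\mathrm{Hom}(\sigma M,CM)$, the sum over the simple objects of $\mathcal P$. For an arbitrary object $M$, a map $\phi:\sigma M\to CM$ has a class $\sum C(\bar f)\,\phi\,\sigma(f)$ in $\mathcal E$. Here $(f,\bar f)$ runs over the inclusions and projections of any decomposition of $M$ into simple objects.

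Let $X$ be a word in $\rho_1$, $\rho_2$ and $\Lambda_0=\Gamma_0\alpha_1\oplus\Gamma_0\alpha_2$. Then $\iota_\theta X=\iota_1X$. Define $L_X\phi$ to be the class of $(\iota_1X)(\phi):\sigma(XM)\to C(XM)$.

**Proposition 6.** *One has $L_{XY}=L_XL_Y$. The operators $L_i=L_{\rho_i}$ satisfy*
$$L_1L_2L_1=L_2L_1L_2,\qquad L_i^2=1+\sum_{g\in\Gamma_0}L_{g\alpha_i}L_i.\tag{12}$$

*Proof.* Multiplicativity is clear. The braid relation holds because $\iota_\theta$ and $\iota_1$ agree on the braid move. For the last relation, decompose $\rho_i^2$. The summand $1$ contributes $\bar SS=1$. The summand $g\rho_i$ carries the factor $\bar T_gT_{\theta g}=[\theta g=g]$. $\square$

The same construction applies to $\sigma:\mathcal M_1\to\mathcal M_2$ and the functor $C_2:\mathcal M_1\to\mathcal M_2$ induced by $\rho_1\rho_2$. It gives a space $\mathcal E_2$ with operators $L$ and $L_g$, $g\in\Gamma_0$. By (8), $C_2y_1=y_2+Np$. Hence
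$$\mathcal E_2=(U_1\otimes U_2)\oplus\bigoplus_{g\in\Gamma_0}\mathbb C\,L_g\eta,$$
where $\eta$ spans $\mathrm{Hom}(y_2,C_2y_1)$.

Let $V_i$ be the space of $D(\Gamma_0)$-invariants in $U_i$. It has dimension $N/k-1$. Fix an isomorphism $\sigma p\cong p$, and use $\sigma$ to identify $V_1,V_2,V_3$ with one space $V$. **We define $R$ as the diagonal block of $k-L$ on $V\otimes V$.**

**Proposition 7.** *Suppose $\theta\ne1$. The diagonal block of $L$ on $U_1\otimes U_2$ preserves $V\otimes V$, and the $L_g$ fix $V\otimes V$ pointwise. There are a root $\lambda$ of $\lambda^2=N\lambda+1$ and a rank one operator $e$ such that*
$$R-R^{-1}=k(1-e),\qquad Re=eR=\lambda e,\qquad\mathrm{Tr}_1e=\mathrm{Tr}_2e=-1.$$

*Proof.* **Weights.** By (10), $L_g$ acts on $U_1\otimes U_2$ as $\nu(g)D(-g/2)\otimes D(g/2)$ for some character $\nu$. For $g\ne0$ its trace on $\mathcal E_2$ is $\nu(g)$, by Proposition 4. Since $L$ conjugates $L_g$ to $L_{-g}$ and $N$ is odd, $\nu=1$.

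A generator of $\Gamma(\alpha_1+2\alpha_2)$ acts trivially on $\mathcal M_1$, and its image under $s_1s_2$ acts trivially on $\mathcal M_2$. It therefore defines an automorphism $\Omega$ of the module functor $C_2$. By (10), after rescaling, $\Omega$ acts on $U_1\otimes U_2$ as $D(h)\otimes D(h)$ for a generator $h$ of $\Gamma$. It commutes with $L$.

Now $V\otimes V$ is the sum of the weight spaces $(\chi,\psi)$ with both $\chi\psi$ and $\chi/\psi$ trivial on $\Gamma_0$. This proves the first two assertions.

Split the functor $C_2$ according to the eigenvalues of $\Omega$. One summand sends $y_1$ to $y_2+ap$ for some $a$. Since $p=\rho y-y$, the image of $p$ under that summand contains $p$ with multiplicity $1+a(N-2)$. The eigenspaces of $D(h)\otimes D(h)$ have dimension $N-2$, except the fixed space, which has dimension $N-1$. So $\eta$ belongs to the summand with eigenvalue $1$.

Write $L\eta=\lambda\eta+u$ with $u\in U_1\otimes U_2$. For $\phi\in U_1\otimes U_2$, let $v(\phi)$ be the coefficient of $\eta$ in $L\phi$. We have just shown that $u$ and $v$ are supported on the $N-1$ lines of weights $(\chi,\chi^{-1})$, $\chi\ne1$. Let $u_\chi$ be the components of $u$ on these lines.

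**Computation of $\lambda$ and $v(u_\chi)$.** By Proposition 1, $\sigma(\kappa)=\kappa$, so $\lambda$ does not depend on $\theta$ or $\sigma$. The tensors $u$ and $v$ involve $\sigma$ only through the lines $\mathrm{Hom}(p,\rho y)$ and $\mathrm{Hom}(y,\rho p)$. So they are independent of $\theta$ up to nonzero scalars.

We may therefore compute with $\theta=1$, where $\Gamma_0=\Gamma$. The $N-1$ lines then carry the distinct nontrivial characters of the $L_g$. The invariant component of $\eta$ is thus an eigenvector of $L$ with eigenvalue $\lambda$, and (12) gives $\lambda^2=N\lambda+1$.

On the other isotypic components, $L^2=1$. Apply this to the corresponding component of $\eta$ and take the coefficient of $\eta$. This gives $v(u_\chi)=(1-\lambda^2)/N=-\lambda$. So, for every $\theta$, the number $v(u_\chi)$ is nonzero and independent of $\chi$.

**Conclusion.** Return to the given $\theta$. Put $\tilde\eta=\sum L_g\eta$ and $\tilde u=\sum L_gu\in V\otimes V$. For $\phi\in V\otimes V$,
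$$L\phi=(k-R)\phi+v(\phi)\tilde\eta,\qquad L\tilde\eta=\tilde u+\lambda\tilde\eta.$$
The relation $L^2=1+kL$ gives
$$1+kR-R^2=\tilde uv,\qquad R\tilde u=\lambda\tilde u,\qquad vR=\lambda v,\qquad v(\tilde u)=(k-N)\lambda.$$
Put $e=\tilde uv/(k\lambda)$. Then $R(R-k+ke)=1$ and $\mathrm{Tr}\,e=-\dim V$. Both partial traces of $e$ are scalar, because $v(u_\chi)$ is constant. Hence they equal $-1$. $\square$

**Proposition 8.** *The operator $R$ satisfies (1) and (2), and $\mathrm{Tr}_iR^{\pm1}=-\lambda^{\mp1}$.*

*Proof.* **Locality.** The summand of $\mathcal E$ at $p$ is $U_1\otimes U_2\otimes U_3$. The functor $\rho_3$, projected to $\mathcal M_1$, sends $y_1$ to $(N-1)y_1$. By Proposition 1, every vector of $U_3$ therefore extends to a morphism of module functors $\mathrm{id}\to\rho_3$ on $\mathcal M_1$. Composition with it is a map $\mathcal E_2\to\mathcal E$ which intertwines the operators of colour $1$ and preserves the labels $M$.

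The same argument applies to $U_1$ and $\mathcal M_3$. Moreover $\sigma$ identifies $\mathcal E_2$ with its analogue in colours $2,3$. So $V^{\otimes3}$ is $\Lambda_0$-invariant pointwise, and the diagonal blocks of $k-L_1$ and $k-L_2$ at $p$ restrict to $R\otimes1$ and $1\otimes R$ on it.

**Block structure.** We work in the $\Lambda_0$-invariants of $\mathcal E$. There the operators $G_i=k-L_i=-L_i^{-1}$ satisfy the braid relation and $G_i^2=kG_i+1$. Let $P,P_1,P_2,P_x$ be the projections onto the summands at the translates of $p,y_1,y_2,x$. By (8), $G_i$ commutes with $P+P_i$. For $\{i,j\}=\{1,2\}$ we claim
$$P_xG_iP_x=kP_x,\qquad G_iP_j=P_xG_iP_j.\tag{13}$$

Let $M$ be a translate of $x$, so that $\rho_iM$ is a translate of $y_j$. This gives the first relation. Furthermore,
$$\mathrm{Hom}(\sigma\rho_iM,C\rho_iM)\cong\mathrm{Hom}(\sigma M,CM)\oplus\bigoplus_g\mathrm{Hom}\big((g\alpha_{i+1})\rho_{i+1}\sigma M,\,CM\big).$$
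By (8), $Cx$ contains only $p$ and translates of $x'$, so the last sum vanishes. Hence $L_i$ maps the image of $P_x$ onto the image of $P_j$. Since $G_iL_i=-1$, the second relation follows.

**The relations.** Write $R_i=PG_iP$. By (13), $P_1G_2P_1=0$, so $PG_1G_2G_1P=R_1R_2R_1$. The same holds with the indices exchanged. This proves (1).

Next take the block $P_x(\cdot)P_1$ of the braid relation:
$$G_1P_2G_2PG_1P_1+k\,G_2P_1G_1P_1=k^2G_2P_1.$$
Multiply on the left by $PG_2P_2G_1$, and use $P_2G_1^2P_2=P_2$. With $F_i=PG_iP_iG_iP=1+kR_i-R_i^2$, we get
$$F_2G_1P_1=k\,PG_2G_1G_2P_1\,(k-G_1)P_1.$$
The braid relation gives $PG_2G_1G_2P_1=R_1R_2\,PG_1P_1$. The quadratic relation gives $PG_1P_1(k-G_1)P_1=R_1\,PG_1P_1$. Multiplying on the right by $G_1P$, we obtain $F_2F_1=kR_1R_2R_1F_1$.

On $V^{\otimes3}$ we have $F_i=k\lambda e_i$, so $e_2e_1=R_1R_2e_1$. The other relation in (2) follows by exchanging the indices.

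Finally, $e$ has rank one and partial traces $-1$. Hence $e_1X_2e_1=-e\otimes\mathrm{Tr}_1X$ for every operator $X$ on $V\otimes V$. In particular $e_1e_2e_1=e_1$, and (2) gives $e_1R_2e_1=\lambda^{-1}e_1$. So $\mathrm{Tr}_1R=-\lambda^{-1}$, and similarly for $\mathrm{Tr}_2$. The value for $R^{-1}$ follows from $R-R^{-1}=k(1-e)$. $\square$

These relations are preserved by $(R,\lambda)\mapsto(-R^{-1},-\lambda^{-1})$. So $\lambda$ may be taken to be either root of $\lambda^2=N\lambda+1$.

## 5. Solutions in the case of real quadratic units

Let $k,n,q$ be as in the Theorem. Put $d=q^n$, $N=d-d^{-1}$ and $M=\begin{pmatrix}k&1\\1&0\end{pmatrix}$. Then $N=\mathrm{tr}\,M^n$ is a multiple of $k$. Reduction modulo $2$ and $3$ shows that $N$ is prime to $6$.

The matrix $\gamma=M^{2n}$ satisfies $\gamma-1=NM^n$. So $G=\mathbb Z^2/\mathbb Z^2(\gamma-1)$ equals $(\mathbb Z/N)^2$. It carries the symmetric bicharacter
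$$\langle u;v\rangle=\exp\big(2\pi i\det(uM^n,v)/N\big)$$
and its even quadratic refinement $\langle u\rangle$.

For $r\in\mathbb Q^2$ and $\tau\notin\mathbb R$, put $\varpi_r(\tau)=(e^{2\pi i(r_1\tau+r_2)};e^{2\pi i\tau})_\infty$. For $|z|>1$ we use the convention $(x;z)_\infty=1/(x/z;1/z)_\infty$. The finite quantum dilogarithm $E=F^+_\gamma$ of [RW] is given by $E(0)=d$ and
$$E(u)=\mu\lim_{\tau\to q}\frac{\varpi_r(\tau)}{\varpi_r(\gamma\tau)},\qquad r=u(1-\gamma)^{-1},\quad u\ne0.$$
Here $\mu$ is the multiplier of the Dedekind function at $\gamma$. The limit depends only on $r$ modulo $\mathbb Z^2$.

Put $\check E(u)=\langle u\rangle E(-u)$. Theorem 2 of [RW] states that
$$E(u)\check E(u)=1\quad(u\ne0),\qquad\frac1N\sum_x\langle x;u\rangle E(x)=\mu\check E(u),\tag{14}$$
$$\frac1N\sum_x\langle x;u\rangle E(x)\check E(x+v)=E(u+v)\check E(u)\check E(v)\qquad\big((u,v)\ne(0,0)\big).\tag{15}$$

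**Proposition 9.** *There is a solution of (3)–(5) on a cyclic group of order $N$, with $\delta=-1/d$, which is invariant under an automorphism with exactly $k$ fixed points.*

*Proof.* Represent classes in $(\mathbb Q/\mathbb Z)^2$ with $0\le r_1<1$. Then $\varpi_{rM}(\tau)\varpi_r(M\tau)$ is Faddeev's function $\Phi_{S,0,1}(z;\tau)$ in the notation of [RW, §2.1], at $z=\{kr_1+r_2\}\tau+r_1$. This function extends to $\tau>0$, with zeros and poles only at $z\in\mathbb Z+\tau\mathbb Z$. So for $r\ne0$ it has a finite nonzero limit $f(r)$ at $\tau=q$. Telescoping gives
$$E(u)=\mu\prod_{j=0}^{2n-1}f(rM^{-j-1})^{(-1)^j}.\tag{16}$$
In particular $E(uM^2)=E(u)$.

The matrix $M^n$ is an involution of $G$ with determinant $-1$. Its eigenspaces $G_\pm$ are cyclic of order $N$, isotropic, and dual to each other.

For $0\ne u\in G_+$, the factors $j$ and $j+n$ in (16) cancel, since $n$ is odd. So $E(u)=\mu$. Summing the second relation of (14) over $u\in G_+$ gives $d+(N-1)\mu=\mu d+N-1$. Hence $\mu=1$.

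Take $\Gamma=G_-$ and regard $\chi\in G_+$ as a character of $\Gamma$, so that $\langle h+\chi\rangle=\chi(h)$. Define
$$A_{g,h}=\frac1N\sum_\chi\chi(g)E(h+\chi).$$
The values of $E$ on $G_+$ give the second relation of (3), and the Fourier relation in (14) gives the first. It follows that $A_{h,g}=\frac1N\sum_\chi\chi(-g)\check E(h+\chi)$. The first relation of (14), together with $E(0)\check E(0)=1+Nd$, now gives (4).

For (5), put $u=g+\chi$ and $v=h+\psi$ in (15). Multiply by $N^{-2}\chi(-a)\psi(-c)$ and sum over $\chi,\psi$. The right side becomes the left side of (5), and the left side becomes $A_{g+c,a}A_{h+a,c}$. At $u=v=0$ the right side of (15) exceeds the left side by $d^3-(N+d)=N^2d$. This accounts for the last term of (5).

Finally $\theta=M^2$ preserves $E$ and the bicharacter, hence $A$. Since $M^2-1=kM$, it has exactly $k$ fixed points on $\Gamma$. $\square$

We have $N/k-1=\sum_{j=1}^m(q^{2j}+q^{-2j})$, and $-q^{-n}$ is a root of $\lambda^2=N\lambda+1$. So Propositions 7–9 prove part 1 of the Theorem.

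Let $\mathcal K$ be the Kauffman skein category with parameters $k$ and $\lambda=-q^{-2m-1}$. It is generated by a crossing, a cup and a cap, subject to the tangle and skein relations [Tu]. Its quotient by negligible morphisms is the category of tensor powers of the vector representation of $U_q(sp(2m))$ [We, TW].

**Proposition 10.** *The solution $R$ defines a fiber functor on $\mathrm{Rep}\,PSp_q(2m)$ with $\dim F(X)=\dim_qX$.*

*Proof.* Write $e=uv$, with $u$ a vector and $v$ a covector. Put $Z=(1\otimes v)(u\otimes1)\in\mathrm{End}(V)$. From $e_1e_2e_1=e_1$ we get $(v\otimes1)(1\otimes u)=Z^{-1}$, which implies that $Z\otimes Z$ fixes $u$ and $v$. By (2), $R_1R_2(u\otimes\phi)=Z\phi\otimes u$. Passing $u$ across two strands then shows that $Z\otimes Z$ commutes with $R$.

We define $F$ on tangles with an even number of strands at each level. A crossing, cup or cap is sent to $R$, $u$ or $v$ if it has an even number of strands on its left. Otherwise it is sent to
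$$(1\otimes Z)R(1\otimes Z^{-1}),\qquad(1\otimes Z)u,\qquad v(1\otimes Z^{-1}).$$
The factors $Z$ cancel in the zigzag and sliding relations, and the other relations are conjugates of those already proved. So $F$ is a monoidal functor on the even part of $\mathcal K$. Closing a strand corresponds to minus the ordinary partial trace.

Let $B_j\subset\mathrm{End}(V^{\otimes j})$ be the algebra generated by the $R_i$. We show that it is semisimple, by Wenzl's induction. The ideal $B_je_jB_j$ of $B_{j+1}$ is a quotient of the basic construction for $B_{j-1}\subset B_j$ with respect to the matrix trace, so it is semisimple. The quotient of $B_{j+1}$ by this ideal is a quotient of a Hecke algebra with parameter $q>1$, so it is semisimple too.

Hence the matrix trace is nondegenerate on each $B_j$, and $F$ kills negligible morphisms. Passing to idempotents gives the fiber functor. The rank of an idempotent is its trace, which is the quantum dimension. $\square$

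For part 3 we use three further results.

- The numbers $E(u)$ are algebraic [RW, Theorem 1]. An automorphism of $\overline{\mathbb Q}$ inverting $q^2$ sends those with $u\ne0$ to the unit circle. This consequence of the rank one Stark conjecture, proved by Radchenko and Wheeler, is recalled in [GRW, §1.2].
- Module categories over unitary fusion categories are unitarizable [GYZ].
- Module equivalences between unitary module categories are isomorphic to unitary ones [Re].

**Proposition 11.** *The operator $R$ can be chosen self-adjoint, and $F$ unitary.*

*Proof.* Apply such an automorphism to the solution of Proposition 9. Then $\delta=q^n>0$ and $\check E=\overline E$, so $\overline{A_{g,h}}=A_{h,g}$. By (6), $\mathcal C$ is then unitary, with $\bar S=S^*$ and $\bar T_g=T_g^*$. The construction of Proposition 2 makes $\mathcal H_W$ unitary, with unitary $\beta$. We choose $\mathcal M_W$ and $\sigma$ unitary.

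The matrix element of $k-R$ between $\phi$ and $\psi$ is
$$\sum_f\psi^*\,C_2(f^*)\,\rho_2(\phi)\,\sigma(f),$$
summed over an orthonormal basis of $U_1$. Frobenius reciprocity $f\mapsto\delta^{1/2}\rho_1(f^*)S^1$ is antiunitary on $U_1$, and $\theta$ fixes $S$. Using the transformed basis turns this sum into the complex conjugate of the one with $\phi$ and $\psi$ exchanged. So $R$ is self-adjoint.

Then $e$ is self-adjoint, and we may take $v=-u^*$. Since $\mathrm{Tr}_2e=-1$, the operator $Z$ is unitary. Hence $F$ preserves adjoints. $\square$

This completes the proof of the Theorem.

*Example: case of $sp(4)$.* Here $n=5$ and $\dim V=(k^2+1)(k^2+4)$, for every $k$ prime to $6$. For $k=1$, the unit $q$ is the golden ratio, $\Gamma=\mathbb Z/11$, and $\dim V=10$. The eigenvalues $q,-q^{-1},-q^{-5}$ of $R$ have multiplicities $77,22,1$, which are those of the Higman–Sims graph. The algebra $F(V\otimes V)$ is $M_{10}(\mathbb C)$ here, whereas it is $\mathbb C^{100}$ in Jaeger's model. The next case, $k=5$, has $\dim V=754$.

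## 6. Conclusion

By Woronowicz duality, the Theorem gives compact quantum groups of Kac type which are monoidally equivalent to $PSp_q(2m)$. Since $m\ge2$, Arano's theorem [Ar] implies that their duals are infinite discrete quantum groups with property (T).

The condition that $kn$ be prime to $6$ was used to divide by $2$ and $3$ in $\Gamma$. We have not removed it, so the ranks $m\equiv1\pmod3$ remain open. They would require Haagerup–Izumi categories of even order. We also have not extended $F$ to the simply connected group, which would need a suitable square root of $Z$.

Finally, $R$ is determined by the Stark units $E(u)$, but we have no closed formula for its entries. A linear equation characterizing them, in the manner of [ABRR], would be valuable.
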